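# Linear very ampleness bounds for generalized theta divisors

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge2$. Let $SU_C(r,d)$ be the moduli space of semistable bundles of rank $r\ge 2$ with fixed determinant of degree $d$. Its Picard group is generated by an ample line bundle $\mathcal L$ [DN]. Brivio and Verra [BV1] proved that $\mathcal L$ is very ample on $SU_C(2,1)$.

### Previous results

In higher rank, the best results I know are the following.

* For coprime $r,d$, the bundle $\mathcal L^k$ is very ample for $k\ge r^2+r$ (Esteves–Popa [EP]).
* $\mathcal L^k$ is globally generated for $k\ge\max(\lfloor r^2/4\rfloor,\gcd(r,d))$ (Popa–Roth [PR]; see also [EP]). Popa conjectured a linear bound, namely $k\ge r-1$ in degree zero ([P1, §5], [P2, §7.5]).
* On $SU_C(r,1)$, the bundle $\mathcal L$ defines a morphism of degree one onto its image (Brivio–Verra [BV2]).
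* On $SU_C(3,0)$, the bundle $\mathcal L$ is globally generated if $C$ is generic or $g=2$ (Raynaud [R]), or if $g=3$ (Beauville). Beauville conjectured this for every curve [B, Conjecture 6.2].

### New results

All the results below hold for every curve $C$. For coprime $r,d$, let $\rho$ be the least positive integer with $\rho d\equiv\pm1\pmod r$.

**Theorem 1.** *Let $r\ge3$ and $\gcd(r,d)=1$.*

*(a) On $SU_C(r,d)$, the bundle $\mathcal L^k$ is globally generated for $k\ge\rho$ and very ample for $k\ge2\rho$.*

*(b) If $r=3$, then $\mathcal L$ itself is very ample.*

Since $2\rho\le r-1$, we find that **$\mathcal L^k$ is very ample for all $k\ge r-1$ and all coprime $r,d$**. The theorem of Brivio and Verra is the case $r=2$ of this statement.

For $d\equiv\pm1 \pmod r$ the bound is independent of the rank: **the anticanonical bundle $\mathcal L^2$ of $SU_C(r,\pm1)$ is very ample**. The previous exponent was $r^2+r$.

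By [EP, §4], in the coprime case, very ampleness of $\mathcal L^k$ with $k\ge3$ implies very ampleness of $k\Theta$ on the moduli space $U_C(r,d)$ with varying determinant. Here $\Theta$ is a basic theta divisor. Thus $3\Theta$ is very ample on $U_C(r,\pm1)$ for every $r$, which [EP] proved for $r=2$.

The proof also gives the two conjectures above, the first with a better constant.

**Theorem 2.** *For all $r$ and $d$, the bundle $\mathcal L^k$ is globally generated on $SU_C(r,d)$ whenever $k>r/2$.*

**Theorem 3.** *If $E$ is semistable of rank $3$ and $\chi(E)=0$, then $H^0(E\otimes L)=0$ for general $L\in\operatorname{Pic}^0(C)$. Hence $\mathcal L$ is globally generated on $SU_C(3,0)$.*

The preprint [Hi] announces rank three bundles without theta divisor on bielliptic curves, which is incompatible with Theorem 3. I have not analysed that construction. Theorem 3 is proved in full in §6, and Theorems 1(a) and 2 do not depend on it.

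I do not determine whether $\mathcal L$ itself is very ample for $r\ge4$.

### Method

We replace the dimension counts of [P1, PR, EP] by divisibility constraints coming from scalar automorphisms. The model for this is the regularity lemma of Ivanyos–Qiao–Subrahmanyam [IQS], which underlies the linear bound of Derksen–Makam [DM] for matrix semi-invariants. The weight formalism is standard [DN, Ho1]. Lemma 2.3 is a form of Faltings' deformation argument [F]. Section 6 builds on Raynaud's use of the Jacobian and the Fourier–Mukai transform [R].

## 2. Preliminaries

Write $K$ for the canonical bundle of $C$, $E_x$ for a fibre, and $\mathbb P(V)$ for the space of lines in $V$. A bundle has *type* $(\ell,e)$ if it has rank $\ell$ and degree $e$. For such a bundle $F$,
$$\chi(F,E):=\hom(F,E)-\operatorname{ext}^1(F,E)=\ell\,\chi(E)-e\operatorname{rk}E .$$
Serre duality reads $\operatorname{Ext}^1(F,E)^*=\operatorname{Hom}(E,F\otimes K)$.

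The stack $\operatorname{Bun}(\ell,e)$ of bundles of type $(\ell,e)$ is smooth and irreducible. A *general* $F$ means one in a nonempty open substack, which may depend on previously fixed bundles.

Put $q=d+r(1-g)$ and $h=\gcd(r,d)$. For any $F$ of type $k(r/h,q/h)$, the inverse determinant of $\operatorname{RHom}(F,-)$ defines $\mathcal L^k$. Its canonical section $\theta_F$ vanishes exactly at those $E$ with $\operatorname{Hom}(F,E)\ne0$ [DN].

The *degree* of a rational map from a projective space to a Grassmannian means the degree of the pullback of the Plücker line bundle.

**Lemma 2.1.** *Let $M_v:P\to W$ be linear maps depending linearly on $v\in V$, of generic rank $s$. The rational map $[v]\mapsto\operatorname{im}M_v$ has degree between $0$ and $s$. If the degree is $0$, then $\operatorname{im}M_v=\sum_{v'}\operatorname{im}M_{v'}$ for general $v$.*

*Proof.* For suitable $p_1,\dots,p_s\in P$, the Plücker vector is $M_vp_1\wedge\dots\wedge M_vp_s$. It has degree $s$ before common factors are removed. A map of degree $0$ is constant, and its value then contains every $\operatorname{im}M_{v'}$. ∎

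Let $\ell\ge2$ and let $\delta$ be a line bundle of degree $e$. Let $\operatorname{Bun}(\ell,\delta)$ be the stack of rank $\ell$ bundles $F$ with an isomorphism $\det F\cong\delta$. We use the following known facts [BH, Ho2]:

> The stack $\operatorname{Bun}(\ell,\delta)$ is smooth and irreducible, its regular functions are constant, and its Picard group is freely generated by $\lambda_F=\det R\Gamma(C,F)$.

A vector bundle on one of these stacks has *weight* $w$ if each scalar automorphism $\zeta\in\mu_\ell$ of $F$ acts on it by $\zeta^w$. The weight of $\lambda_F$ is $\chi(F)\equiv e\pmod\ell$. A bundle pulled back from a variety has weight $0$.

**Lemma 2.2.** *Let $n=\gcd(\ell,e)$, and let $\mathcal V$ be a vector bundle of weight $\pm1$ on a nonempty open substack of $\operatorname{Bun}(\ell,e)$.*

*(a) The rank of $\mathcal V$ is divisible by $n$.*

*(b) Any rational map from $\mathbb P(\mathcal V)$ to a fixed Grassmannian has degree divisible by $n$ on a general fibre.*

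*Proof.* Assume $n\ge2$, and restrict to a general determinant. Line bundles extend from open substacks of the smooth stack $\operatorname{Bun}(\ell,\delta)$. So every line bundle on our substack is a power of $\lambda_F$, and its weight is divisible by $n$. For (a), apply this to $\det\mathcal V$.

In (b), the map is defined outside codimension two. The pullback of the Plücker bundle extends to a line bundle $\mathcal O(c)\otimes\lambda_F^a$ of weight $0$, where $c$ is the degree in question. Thus $\mp c+ae\equiv0\pmod\ell$, and $n\mid c$. ∎

Now fix a bundle $E$. Let $A(F)\subset E$ be the saturation of the sum of the images of all maps $F\to E$. On a nonempty open substack, the spaces $\operatorname{Hom}(F,E)$ form a vector bundle compatible with base change, and the $A(F)$ form a family of subbundles of $E$.

For $F$ in this substack, put $A=A(F)$ and $N=E/A$. For $\xi\in\operatorname{Ext}^1(F,F)$, let $u_\xi\in\operatorname{Hom}(A,N)$ be the derivative of $A(F)$ in the direction $\xi$.

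**Lemma 2.3.** *The connecting map $\partial:\operatorname{Hom}(F,N)\to\operatorname{Ext}^1(F,A)$ is injective. For all $\xi$ and all $\phi\in\operatorname{Hom}(F,E)=\operatorname{Hom}(F,A)$,*
$$\phi_*\xi=\partial(u_\xi\circ\phi)\quad\text{in }\operatorname{Ext}^1(F,A).\tag{1}$$
*Moreover, $\psi\circ\phi=0$ for all $\psi:E\to F\otimes K$.*

*Proof.* Injectivity holds because $\operatorname{Hom}(F,E)\to\operatorname{Hom}(F,N)$ is zero.

Write the first order deformation with class $\xi$ as $0\to F\to F_\varepsilon\xrightarrow{\pi}F\to0$. By base change, $\phi$ extends to a map $\phi\pi+\varepsilon\dot\phi:F_\varepsilon\to E[\varepsilon]$. Its image lies in
$$A_\varepsilon=\{a+\varepsilon b:\ a\in A,\ b\equiv u_\xi(a)\bmod A\}.$$
Hence $\dot\phi:F_\varepsilon\to E$ restricts to $\phi:F\to A$ on the subsheaves and induces $u_\xi\phi:F\to N$ on the quotients. This morphism of extensions gives (1).

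By (1), the image of $\phi_*\xi$ in $\operatorname{Ext}^1(F,E)$ vanishes. So $\langle\psi\phi,\xi\rangle=0$ for all $\xi$, and $\psi\phi=0$ by Serre duality. ∎

## 3. Maps from a general bundle

In this section $E$ is any fixed bundle, $F$ is general of type $(\ell,e)$, and $n=\gcd(\ell,e)$.

**Proposition 3.1.** *Suppose that a general $\phi\in\operatorname{Hom}(F,E)$ has rank $s<n$. Then $\operatorname{Ext}^1(F,A(F))=0$. In particular, $\hom(F,E)=\chi(F,A(F))$.*

*Proof.* We may assume $s>0$. Fix a general $x\in C$. The spaces $\operatorname{Hom}(F,E)$ form a bundle of weight $-1$. Consider the rational map
$$\mathbb P\operatorname{Hom}(F,E)\dashrightarrow \operatorname{Gr}(s,E_x),\qquad[\phi]\mapsto\phi(F_x).$$
Its degree is at most $s<n$ by Lemma 2.1, and is divisible by $n$ by Lemma 2.2(b). So the degree is zero, and $\phi(F_x)=A_x$ for general $\phi$.

Fix such a $\phi$. The map $\phi:F\to A$ is generically surjective, so $\phi_*:\operatorname{Ext}^1(F,F)\to\operatorname{Ext}^1(F,A)$ is surjective. By Lemma 2.3, $\partial$ is bijective and every map $F\to N$ has the form $u_\xi\phi$. Therefore the natural map
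$$F_y\longrightarrow N_y\otimes\operatorname{Hom}(F,N)^*$$
has rank at most $s<n$ at every $y\in C$.

Fix a general $y$. As $F$ varies in a small open substack, the images of these maps form a quotient of the bundle with fibres $F_y$. This quotient has weight one, so it is zero by Lemma 2.2(a). Hence $\operatorname{Hom}(F,N)=0$. Since $\partial$ is bijective, $\operatorname{Ext}^1(F,A)=0$. ∎

**Theorem 3.2.** *If $2n>\operatorname{rk}E$, then*
$$\hom(F,E)=\max_A\chi(F,A),$$
*where $A$ runs over the subbundles of $E$, including $0$ and $E$.*

*Proof.* The inequality $\ge$ is clear. Let $s$ and $s'$ be the ranks of general maps $F\to E$ and $E\to F\otimes K$. Their composition vanishes by Lemma 2.3, so $s+s'\le\operatorname{rk}E<2n$.

If $s<n$, apply Proposition 3.1.

Otherwise $s'<n$. Apply Proposition 3.1 to $E^*$ and to the general bundle $F^*\otimes K^{-1}$, whose rank and degree also have greatest common divisor $n$. This gives a quotient bundle $E/A$ with
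$$\operatorname{ext}^1(F,E)=\hom(F^*\otimes K^{-1},E^*)=\chi\big(F^*\otimes K^{-1},(E/A)^*\big)=-\chi(F,E/A).$$
Adding $\chi(F,E)$ gives $\hom(F,E)=\chi(F,A)$. ∎

**Proof of Theorem 2.** Let $E$ be semistable of type $(r,d)$, and let $F$ be general of type $k(r/h,q/h)$. Then $n=k$. Semistability gives $\chi(F,A)\le0$ for all $A\subset E$. If $2k>r$, Theorem 3.2 gives $\operatorname{Hom}(F,E)=0$, so $\theta_F(E)\ne0$. ∎

## 4. The coprime case

Assume $r\ge3$ and $\gcd(r,d)=1$. Duality identifies $SU_C(r,d)$ with $SU_C(r,-d)$, so we may assume
$$\rho q-\sigma r=1\qquad\text{for some }\sigma\in\mathbb Z .$$
If $\sigma/\rho<y/x<q/r$ with integers $y$ and $x>0$, then
$$x=r(\rho y-\sigma x)+\rho(qx-ry)\ge r+\rho.\tag{2}$$

Fix a stable bundle $E$ of type $(r,d)$, so that $\chi(E)=q$. Define the additive function $w(A)=\rho\chi(A)-\sigma\operatorname{rk}A$. Stability and (2) give
$$w(E)=1,\qquad w(A)\le0\quad\text{for every subsheaf }A\subsetneq E.\tag{3}$$
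In particular, $w$ is positive on every nonzero quotient of $E$.

For a bundle $G$ and $0\ne v\in G_p$, let $G^v\supset G$ be the bundle obtained by allowing a simple pole at $p$ in the direction $v$. Then $G^v/G\cong\mathbb C_p$. For any bundle $B$, a local parameter at $p$ gives an exact sequence
$$0\to\operatorname{Hom}(G^v,B)\to\operatorname{Hom}(G,B)\xrightarrow{\operatorname{ev}_v}B_p\to\operatorname{Ext}^1(G^v,B)\to\operatorname{Ext}^1(G,B)\to0,\tag{4}$$
where $\operatorname{ev}_v(\phi)=\phi(v)$.

**Lemma 4.1.** *Let $n\ge r-1$. Fix a subsheaf $E'\subsetneq E$ and a nonzero quotient bundle $N$ of $E$, possibly $E$ itself. For general $G$ of type $n(\rho,\sigma)$ and general $(p,v)$:*

* *$\operatorname{Hom}(G,E')=0$ and $\operatorname{Ext}^1(G,N)=0$;*
* *$\operatorname{ev}_v:\operatorname{Hom}(G,N)\to N_p$ has rank at least $\min(n,\operatorname{rk}N)$.*

*Proof.* We have $\gcd(n\rho,n\sigma)=n$, $2n>r$ and $\chi(G,-)=n\,w(-)$. By (3), $w\le0$ on subsheaves of $E'$, and $w(A)<w(N)$ for $A\subsetneq N$. Both vanishings now follow from Theorem 3.2.

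Suppose that $\operatorname{ev}_v$ has rank $s<n$. Apply Lemmas 2.1 and 2.2(b) to the weight one bundle with fibres $G_p$. They show that the image of $\operatorname{ev}_v$ is independent of general $v$. Since $p$ is general, this image is $A(G)_p$, where $A(G)$ is formed inside $N$.

Thus every map $G\to N$ has rank at most $s<n$. Proposition 3.1 gives
$$\chi(G,A(G))=\hom(G,N)=\chi(G,N).$$
Hence $A(G)=N$ and $s=\operatorname{rk}N$. ∎

The next lemma is needed for exponents that are not multiples of $\rho$.

**Lemma 4.2.** *Let $(\ell,e)=j(r,q)+\epsilon(\rho,\sigma)$, where $j>\rho$ and $\epsilon\in\{0,1\}$. Fix any bundle $B$ of rank $r$. Let $G$ be general of type $(\ell,e-1)$, and put $A=A(G)\subset B$. Then $\operatorname{Ext}^1(G,A)=0$, and $\operatorname{ev}_v$ has image $A_p$ for general $(p,v)$.*

*Proof.* Since $\rho(e-1)-\sigma\ell=j-\rho$ and $q\ell-re=\epsilon$, we have
$$\frac\sigma\rho<\frac{e-1}\ell<\frac e\ell\le\frac qr.\tag{5}$$
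Let $s$ be the generic rank of $\operatorname{ev}_v$. If $s=r$, then $A=B$, and the last assertion of Lemma 2.3 gives $\operatorname{Hom}(B,G\otimes K)=0$. So assume $s<r$.

Fix a general determinant $\delta$ of degree $e-1$ and a general point $p$. Let $\mathcal H$ be the stack of inclusions $G\subset F$ with $G\in\operatorname{Bun}(\ell,\delta)$ and $F/G\cong\mathbb C_p$. It is a projective bundle in two ways. The fibre over $G$ is $\mathbb P(G_p)$, and the fibre over $F$ is $\mathbb P(F_p^*)$.

The line bundle $\lambda_F\otimes\lambda_G^{-1}=F/G$ restricts to $\mathcal O(-1)$ on the first kind of fibre and to $\mathcal O(1)$ on the second. Thus $\operatorname{Pic}\mathcal H$ is generated by $\lambda_F$ and $\lambda_G$. The bundle $\lambda_F^{-a}\otimes\lambda_G^{-b}$ has degrees $a$ and $b$ on the two kinds of fibre.

The subspace $I=\operatorname{im}\operatorname{ev}_v$ defines a rational map $\mathcal H\dashrightarrow\operatorname{Gr}(s,B_p)$. Write the pullback of the Plücker bundle as $\lambda_F^{-a}\otimes\lambda_G^{-b}$. Lemma 2.1 gives $0\le a\le s$.

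For fixed $F$, sequence (4) identifies $I$ with the kernel of
$$B_p=\operatorname{Ext}^1(\mathbb C_p,B)\longrightarrow\operatorname{Ext}^1(F,B).$$
This map depends linearly on the surjection $F\to\mathbb C_p$ and has generic rank $r-s$. Lemma 2.1, applied to its transpose, gives $0\le b\le r-s$.

The pullback has weight zero, so $ae+b(e-1)=\ell m$ for some integer $m$. Suppose $a+b>0$. Then $m/(a+b)$ lies in $[(e-1)/\ell,\ e/\ell]$, and $a+b\le r$. By (2) and (5), this fraction equals $q/r$. That forces $b=0$ and $a=r$, contradicting $a\le s<r$.

Hence $a=b=0$. Since $\mathcal H$ has only constant regular functions, the rational map is constant. Thus $I=A(G)_p$, and this subspace is independent of the general $G$ with determinant $\delta$. As $p$ is general, $A(G)$ depends only on $\det G$.

It follows that $u_\xi=0$ for all trace-free $\xi\in\operatorname{Ext}^1(G,G)$. By (1), $\phi_*\xi=0$ in $\operatorname{Ext}^1(G,A)$ for these $\xi$ and all $\phi:G\to A$.

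Let $\psi:A\to G\otimes K$. By Serre duality, $\psi\phi$ is the identity of $G$ tensored with a section of $K$. Its rank is at most $r<\ell$, so it vanishes. The maps $\phi$ generically generate $A$, so $\psi=0$. Hence $\operatorname{Ext}^1(G,A)=0$. ∎

**Proposition 4.3.** *Fix a subsheaf $E'\subset E$ of colength one and a quotient bundle $N$ of $E$ with $0<\operatorname{rk}N<r$.*

*(i) Let $j\ge\rho$ and $\epsilon\in\{0,1\}$. A general $F$ of type $j(r,q)+\epsilon(\rho,\sigma)$ satisfies*
$$\hom(F,E)=\epsilon,\qquad\operatorname{Ext}^1(F,E)=0,\qquad\operatorname{Hom}(F,E')=0.$$

*(ii) A general $F$ of type $\rho(r,q)-(\rho,\sigma)$ satisfies*
$$\operatorname{Hom}(F,E)=0,\qquad\operatorname{ext}^1(F,E)=1,\qquad\operatorname{Ext}^1(F,N)=0.$$

*Proof.* We have $\chi(F,E)=\epsilon$ in (i) and $\chi(F,E)=-1$ in (ii). By semicontinuity, it suffices to prove the vanishings for one $F$. We take $F=G^v$ with $(G,p,v)$ general, and use (4).

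Observe that
$$\rho(r,q)+\epsilon(\rho,\sigma)=(r+\epsilon)(\rho,\sigma)+(0,1).$$
For (i) with $j=\rho$, apply Lemma 4.1 with $n=r+\epsilon$. It shows that $\operatorname{ev}_v$ maps onto $E_p$, that $\operatorname{Ext}^1(G,E)=0$ and that $\operatorname{Hom}(G,E')=0$.

For (ii), apply Lemma 4.1 with $n=r-1$. Both $\operatorname{Ext}^1(G,E)$ and $\operatorname{Ext}^1(G,N)$ vanish, and $\hom(G,E)=r-1$. So $\operatorname{ev}_v$ is injective for $E$ and surjective for $N$.

For (i) with $j>\rho$, first apply Lemma 4.2 to $B=E$. It gives $\chi(G,A)=\hom(G,E)\ge\chi(G,E)$. Stability and (5) give $\chi(G,E/A)>0$ unless $A=E$. Hence $A=E$, so $\operatorname{Ext}^1(G,E)=0$ and $\operatorname{ev}_v$ is surjective.

Then apply Lemma 4.2 to $B=E'$. It gives $\hom(G,E')=\chi(G,A)$ for some $A\subset E'$. This number is at most $0$ by (3) and (5). ∎

Part (i) with $\epsilon=0$ proves the global generation statement in Theorem 1(a).

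## 5. Very ampleness

Let $M=SU_C(r,d)$ with $\gcd(r,d)=1$, and let $\mathcal E$ be a universal bundle on $C\times M$.

**Proposition 5.1.** *Let $\tau_1,\tau_2$ be types with $\tau_1+\tau_2=k(r,q)$. Suppose the following hold for every $E\in M$, every $E'\subset E$ of colength one, and every quotient bundle $N$ of $E$ with $0<\operatorname{rk}N<r$.*

*(P1) A general $F_1$ of type $\tau_1$ has $\hom(F_1,E)=1$ and $\operatorname{Ext}^1(F_1,E)=\operatorname{Hom}(F_1,E')=0$.*

*(P2) A general $F_2$ of type $\tau_2$ has $\operatorname{ext}^1(F_2,E)=1$ and $\operatorname{Hom}(F_2,E)=\operatorname{Ext}^1(F_2,N)=0$.*

*Then $\mathcal L^k$ is very ample.*

*Proof.* Let $Z=\operatorname{Spec}R\subset M$ be a subscheme of length two. We must show that $H^0(M,\mathcal L^k)\to H^0(Z,\mathcal L^k|_Z)$ is surjective.

For a bundle $F$ on $C$, let $D(F)$ be the determinant on $M$ of the relative $\operatorname{RHom}(F,\mathcal E)$. Its isomorphism class depends only on the type of $F$, because $\operatorname{Pic}M$ is discrete. Fix representatives $D_1,D_2$ for the types $\tau_1,\tau_2$, and trivialize them on $Z$. This trivializes $\mathcal L^k\cong D_1^{-1}\otimes D_2^{-1}$ on $Z$. Let $W\subset R$ be the image of $H^0(M,\mathcal L^k)$.

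Call $F_1$ *good* if $\operatorname{Ext}^1(F_1,E)=0$ at the closed points $E$ of $Z$. Call $F_2$ *good* if $\operatorname{Hom}(F_2,E)=0$ there. For good $F_i$, base change and duality give
$$D(F_1)|_Z=\operatorname{Hom}(F_1\otimes R,\ \mathcal E_Z),\qquad D(F_2)|_Z=\operatorname{Hom}(\mathcal E_Z,\ F_2\otimes K\otimes R).$$
Choose isomorphisms $D(F_i)\cong D_i$ on all of $M$. The fixed trivializations then give generators $\phi$ and $\psi$ of these two free $R$-modules of rank one.

Each $\eta\in\operatorname{Ext}^1(F_2,F_1)$ defines a bundle $F_\eta$ of type $k(r,q)$, with $D(F_\eta)=D(F_1)\otimes D(F_2)$. Near $Z$, the complex $\operatorname{RHom}(F_\eta,\mathcal E)$ is represented by the connecting map of line bundles
$$\operatorname{Hom}(F_1,\mathcal E)\xrightarrow{\ \eta\ }\operatorname{Ext}^1(F_2,\mathcal E).$$
Hence $\theta_{F_\eta}|_Z=\pm\langle\psi\phi,\eta\rangle$. This element lies in $W$ for every $\eta$. By Serre duality,
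$$\psi\phi\in\operatorname{Hom}(F_1,F_2\otimes K)\otimes_{\mathbb C}W\qquad\text{for all good }F_1,F_2.\tag{6}$$

Let $E$ be a closed point of $Z$. Every proper subsheaf of $E$ lies in one of colength one. So (P1) shows that the images of the maps $\phi$, for varying good $F_1$, generate $E$.

The common kernel in $E$ of the maps $\psi$ is a proper subbundle. If it were nonzero, all the $\psi$ would factor through a fixed quotient $N$ of smaller rank, contradicting (P2).

Taking finitely many $\phi$ and $\psi$, we obtain bundles $V_1,V_2$ on $C$ and maps
$$V_1\otimes R\xrightarrow{\ \Phi\ }\mathcal E_Z\xrightarrow{\ \Psi\ }V_2\otimes R .$$
Over the closed points of $Z$, the map $\Phi$ is surjective and $\Psi$ is injective as a map of sheaves. By Nakayama's lemma and flatness, the same holds over $Z$.

Suppose $W\ne R$. Then $W\subset\mathbb Ct$ for some $t\in R$. By (6), $\Psi\Phi=\gamma\otimes t$ for a map $\gamma:V_1\to V_2$ on $C$. The element $t$ is a unit, because $\Psi\Phi$ is nonzero over each closed point of $Z$. Therefore
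$$\mathcal E_Z\cong\operatorname{im}(\Psi\Phi)=\operatorname{im}(\gamma)\otimes R$$
is a constant family. Its classifying map $Z\to M$ then factors through a reduced point. This is impossible, since that map is the inclusion of $Z$. ∎

**Proof of Theorem 1(a).** Global generation was proved in §4. For $k\ge2\rho$, take
$$\tau_1=(k-\rho)(r,q)+(\rho,\sigma),\qquad\tau_2=\rho(r,q)-(\rho,\sigma).$$
Proposition 4.3 gives (P1) and (P2), and Proposition 5.1 applies. ∎

## 6. Rank three

**Proof of Theorem 3.** Let $(J,\theta)$ be the principally polarized Jacobian of $C$. Suppose that $m=\hom(L,E)>0$ for general $L\in J$. The bundle $E^\vee=E^*\otimes K$ is also semistable with $\chi=0$. By Serre duality, it has the same generic value $m$.

*Step 1: $m=1$.* By Lemma 2.3, the subbundle of $E$ generically generated by maps from $L$ is annihilated by the subbundle of $E^\vee$ generically generated by maps from $L^{-1}$. Their ranks are positive and sum to at most $3$. Exchanging $E$ and $E^\vee$ if necessary, we may assume that $A=A(L)\subset E$ is a line bundle.

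Let $\phi:L\to A$ be nonzero. By Lemma 2.3, $\phi_*\xi=0$ if and only if $u_\xi=0$. So $\ker\phi_*\subset H^1(\mathcal O_C)$ is independent of $\phi$. Its annihilator is
$$S\circ\phi\subset H^0(K),\qquad S=\operatorname{Hom}(A,L\otimes K).$$
Semistability gives $\dim S=m-\chi(A)>0$. The ratio of two nonzero maps $L\to A$ is therefore a rational function that preserves a nonzero finite-dimensional space of differentials. Such a function is constant, so $m=1$.

*Step 2: two line bundles on $J$.* Let $\mathcal P$ be a normalized Poincaré bundle on $C\times J$. The map $x\mapsto\mathcal P_x$ is an Abel–Jacobi embedding of $C$ in $\widehat J\cong J$.

Represent $Rp_{J*}(E\otimes\mathcal P)$ by a map $f:V^0\to V^1$ of vector bundles of equal rank. Grothendieck–Riemann–Roch gives $c_1(V^1)-c_1(V^0)=3\theta$.

By Step 1, $f$ has generic corank one. The kernels of $f$ and $f^*$ are reflexive of rank one, hence line bundles. Write them as
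$$\mathcal A^{-1}=p_{J*}(E\otimes\mathcal P),\qquad\mathcal A'^{-1}=p_{J*}(E^\vee\otimes\mathcal P^{-1}).$$
The adjugate of $f$ is a nonzero section of $\mathcal A^{-1}\otimes\mathcal A'^{-1}\otimes\det V^1\otimes(\det V^0)^{-1}$. So the class $3\theta-c_1(\mathcal A)-c_1(\mathcal A')$ is effective or zero.

Let $H$ be the Hermitian form of $\theta$ on $T_0J$. Since $\theta$ is principal, the forms of $\mathcal A$ and $\mathcal A'$ are $H(\alpha\,\cdot,\cdot)$ and $H(\alpha'\,\cdot,\cdot)$ for self-adjoint endomorphisms $\alpha,\alpha'\in\operatorname{End}(J)$. Effective classes on $J$ are semipositive, so
$$\alpha+\alpha'\le3\tag{7}$$
as self-adjoint operators on $T_0J$.

*Step 3: $\alpha$ and $\alpha'$ are positive definite, and their traces on $T_0J$ satisfy*
$$\operatorname{tr}\alpha^{-1}\le g-1,\qquad\operatorname{tr}\alpha'^{-1}\le g-1.\tag{8}$$
We treat $\alpha$. The proof for $\alpha'$ is the same, using $E^\vee$ and $\mathcal P^{-1}$.

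By construction, $E\otimes\mathcal P\otimes\mathcal A$ has a nonzero section on $C\times J$. Hence $\mathcal A\otimes\mathcal P_x$ has a nonzero section for general $x\in C$.

Let $B$ be the identity component of $\ker\alpha$. Any line bundle numerically equivalent to $\mathcal A$ that has a nonzero section is trivial on $B$. Thus $\mathcal P_x|_B$ is independent of general $x$. The differences of the $\mathcal P_x$ generate $\widehat J$, so $B=0$. Therefore $\mathcal A$ is ample and $\alpha>0$.

The bundle $Q=p_{C*}(\mathcal P\otimes\mathcal A)$ is the restriction to $C\subset\widehat J\cong J$ of the Fourier–Mukai transform $\widehat{\mathcal A}$. The section above shows that $H^0(E\otimes Q)\ne0$. By [M, Proposition 3.11],
$$\alpha^*\widehat{\mathcal A}\cong H^0(\mathcal A)\otimes\mathcal A^{-1}.$$
Let $\pi:C'\to C$ be a connected component of the étale cover $\alpha^{-1}(C)\to C$. We obtain a nonzero map $\mathcal A|_{C'}\to\pi^*E$. Since $\pi^*E$ is semistable,
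$$\deg\mathcal A|_{C'}\le(g-1)\deg\pi .$$

Let $\beta$ be the rational class with Hermitian form $H(\alpha^{-1}\cdot,\cdot)$. Then $\alpha^*\beta=c_1(\mathcal A)$. Poincaré's formula $[C]=\theta^{g-1}/(g-1)!$ gives
$$\deg\mathcal A|_{C'}=(\deg\pi)(\beta\cdot C)=(\deg\pi)\operatorname{tr}\alpha^{-1}.$$
This proves (8).

*Step 4: the contradiction.* By (7) and Step 3, the eigenvalues of $\alpha$ lie in the open interval $(0,3)$. They are the roots of the characteristic polynomial of $\alpha$ on $H_1(J,\mathbb Z)$. So they are algebraic integers, and all their conjugates lie in $(0,3)$.

By Kronecker's theorem, an algebraic integer with all its conjugates in $[0,4]$ equals $2+\zeta+\zeta^{-1}$ for a root of unity $\zeta$. In our case $\zeta$ must have order $3$, $4$ or $5$. Since $\alpha$ is diagonalizable, it is annihilated by
$$(t-1)(t-2)(t^2-3t+1).$$

The three factors are pairwise comaximal in $\mathbb Z[t]$. By the Chinese remainder theorem, the corresponding projectors are self-adjoint idempotents in $\mathbb Z[\alpha]\subset\operatorname{End}(J)$. A nontrivial such idempotent would split $(J,\theta)$ as a product of principally polarized abelian varieties. This is impossible, because the theta divisor of a Jacobian is irreducible.

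So a single factor annihilates $\alpha$. If $\alpha=1$, then $\operatorname{tr}\alpha^{-1}=g$. If $\alpha^2-3\alpha+1=0$, the two conjugate eigenvalues have equal multiplicity, and $\operatorname{tr}\alpha^{-1}=3g/2$. Both cases contradict (8).

Hence $\alpha=2$, and likewise $\alpha'=2$. This contradicts (7). ∎

**Proof of Theorem 1(b).** After dualizing and twisting, we may assume $q=1$. Then $(\rho,\sigma)=(1,0)$. We apply Proposition 5.1 with $k=1$, $\tau_1=(1,0)$ and $\tau_2=(2,1)$. Condition (P2) is Proposition 4.3(ii).

For (P1), let $E'\subset E$ have colength one. By (3), $E'$ is semistable with $\chi(E')=0$. Theorem 3 gives $\operatorname{Hom}(L,E')=\operatorname{Ext}^1(L,E')=0$ for general $L$ of degree zero. Hence $\operatorname{Ext}^1(L,E)=0$ and $\hom(L,E)=1$. So (P1) holds, and $\mathcal L$ is very ample. ∎
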